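# Exact form of the Chekanov–Pushkar' estimates: quasifunctions and diameters of embedded manifolds

Claude

*Autonomous unpublished manuscript*

## Introduction

Chekanov [5] estimated the number of critical points of a Legendrian submanifold of $J^1M$ isotopic to the 1-jet of a function. Pushkar' [17] extended the estimate to $E$-quasifunctions, where $E$ is a bundle over $M$. He also proved that a generic immersion of a closed manifold $M^n$ in Euclidean space has at least $\frac12(B^2+(n-1)B)$ diameters, where $B=\dim H_*(M,\mathbf Z_2)$. Both estimates are homological. This paper finds the exact minima, for quasifunctions when $\dim M\ge8$ and for diameters when the codimension is large.

For quasifunctions the best known lower bound is the stable Morse number [7], [10], [14]; see [8], [11] for other settings. Damian [7] showed that it can be smaller than the Morse number. Arnold asked whether the Morse number itself is a lower bound for intersections with the zero section of $T^*M$ (see [1] and the introduction to [8]). The analogous conjecture on fixed points was recently disproved for certain closed symplectic manifolds [16], but I know of no earlier answer for cotangent bundles. We prove that the stable Morse number is attained for every bundle over a base of dimension at least 8. In particular, the answer to Arnold's question is negative.

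For diameters, we prove that the minimum in large codimension is the Morse number of the space of unordered pairs of points of $M$. For simply connected $M$ we compute it from the homology of $M$. It can exceed Pushkar's bound by any amount.

In §1 the exact form of the Chekanov–Pushkar' theorem is proved, and in §2 it is applied to Arnold's question. In §3 the least number of diameters is determined, and in §4 it is computed for simply connected manifolds. The limits of these results are discussed in §5.

# 1 Critical points of quasifunctions

## 1.1 Formulation of the basic theorem

Let $p:E\to M$ be a smooth bundle of closed connected manifolds, $n=\dim M$, $e=\dim E$. Suppose the fibrewise differential of a function $h$ on $E$ is transversal to zero. To each fibrewise critical point assign the derivative of $h$ along the base and the value $z$ of $h$. This gives an immersed Legendrian manifold $\Lambda_h\subset J^1M=T^*M\times\mathbf R$.

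*Definition* ([17]). An *$E$-quasifunction* is a Legendrian submanifold isotopic, through Legendrian embeddings, to some embedded $\Lambda_h$. Its *critical points* are the points that project to the zero section of $T^*M$. Such a point is *non-degenerate* if the projection is transversal to the zero section there.

A *complex* will mean a finite chain complex of based free modules over the group ring $\mathbf Z\pi$ of the fundamental group. Its *rank* is the total number of basis elements. Let $\mu(E)$ be the least rank of a complex simply homotopy equivalent to the cellular complex $C_*(\widetilde E)$ of the universal covering.

By [7, Theorem 2.2], $\mu(E)$ is the *stable Morse number*. This is the least number of critical points of a Morse function on $E\times\mathbf R^k$, $k\ge 0$, that differs from a non-degenerate quadratic form on $\mathbf R^k$ by a function with bounded differential. Tensoring with $\mathbf Z$ shows that $\mu(E)$ is at least the bound $\sum(b_i+2q_i)$ of [17, Theorem 1.1], where $b_i$ and $q_i$ are the Betti and torsion numbers of $E$.

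**Theorem 1.1** *Suppose $\dim M\ge8$. Then the least number of critical points of an $E$-quasifunction with non-degenerate critical points equals $\mu(E)$.*

*Moreover, some compactly supported Hamiltonian diffeomorphism of $T^*M$ takes the zero section to a manifold that meets the zero section transversally in exactly $\mu(M)$ points.*

The lower bound is known, in all dimensions. Indeed, by [17, Theorem 1.2] every $E$-quasifunction is generated by a function on $E\times\mathbf R^k$ of the kind just described, and the two have the same critical points. What has to be proved is that the bound is attained.

## 1.2 Complexes and handles

A complex $\mathbf Z\pi\xrightarrow{1}\mathbf Z\pi$ in two adjacent degrees is called *elementary*. A matrix is called *simple* if it is a product of elementary matrices and diagonal matrices with entries $\pm g$, $g\in\pi$. The two lemmas of this subsection are variants of classical results (compare [19]).

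**Lemma 1.2** *Let $C$ and $D$ be simply equivalent complexes, with $D$ concentrated in degrees $[a,b]$, $a<b$.*

*(i) $C$ is simply equivalent to a complex of the same rank concentrated in $[a,b]$.*

*(ii) If $C$ is concentrated in $[a,b]$, there are sums $T,T'$ of elementary complexes in these degrees and an isomorphism $D\oplus T\to C\oplus T'$ whose matrix in every degree is simple.*

*Proof:* (i) If the lowest degree $i$ of $C$ is less than $a$, then $\partial:C_{i+1}\to C_i$ has a section $\sigma$. Move $C_i$ to degree $i+2$ and give it the differential $\sigma$. This is a simple equivalence: it adds and removes elementary summands and makes elementary changes of basis. Repeat, and treat the degrees above $b$ dually.

(ii) For $a<i\le b$ add to $D$ the complex $C_i\xrightarrow1C_i$ in degrees $i,i-1$, mapped to $C$ by $(1,\partial)$. The given equivalence becomes surjective. Its kernel is a contractible direct summand, hence a sum of complexes $P\xrightarrow1P$ with $P$ stably free. Adding elementary complexes makes each $P$ free.

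We obtain an isomorphism $\phi:D\oplus T\to C\oplus T'$ whose Whitehead torsions satisfy $\sum(-1)^i\tau(\phi_i)=0$. Enlarge $T,T'$ and change bases in $T'$, equally at the two ends of each summand, so that $\tau(\phi_a),\dots,\tau(\phi_{b-1})$ vanish in turn. Then $\tau(\phi_b)=0$ too. After one more enlargement all the matrices are simple. □

We use the following operations from the proof of the $s$-cobordism theorem [13], [15]. They apply to a handle decomposition, ordered by index, of a connected manifold of dimension $d\ge6$.

- **(H1)** The birth of a pair of handles adds an elementary summand to the handle complex.
- **(H2)** For $2\le i\le d-2$, handle slides realize any simple change of basis in degree $i$.
- **(H3)** For $2\le i\le d-3$, two handles spanning an elementary summand in degrees $i+1,i$ can be cancelled. For $i=2$ we require that the level just below the 2-handle, attached last among those of its index, have fundamental group $\pi$. For $i=d-3$ we require the dual condition on the $(d-2)$-handle.

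**Lemma 1.3** *Let $V$ be a connected cobordism of dimension $d\ge6$, compact or trivial outside a compact set. Let $g$ be a Morse function on $V$ with indices in $[2,d-2]$. Suppose that $\pi_1\partial_+V\to\pi_1V$ is injective and that $\pi_1\partial_-V\to\pi_1V$ has abelian kernel.*

*Then any complex $C$ in degrees $[2,d-2]$ that is simply equivalent to the complex of $g$ is the complex of a Morse function equal to $g$ outside a compact subset of the interior.*

*Proof:* By Lemma 1.2, (H1) and (H2), we may assume that the handle complex is $C\oplus T'$. It remains to cancel $T'$ by (H3). The condition for $i=d-3$ follows from the assumption on $\partial_+V$.

For $i=2$, let $A$ be the abelian kernel. Then $A=H_1(\widetilde{\partial_-V})$, where the covering is induced from $\widetilde V$. The boundary map $H_2(\widetilde V,\widetilde{\partial_-V})\to A$ is onto, and $C_2$ generates its source. Hence the attaching circles of the handles of $C_2$ normally generate $A$. Once these handles are attached, the level has fundamental group $\pi$. □

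## 1.3 Proof of Theorem 1.1

By Lemma 1.2(i), there is a complex $C$ of rank $\mu(E)$ in degrees $[0,e]$ that is simply equivalent to $C_*(\widetilde E)$. Put $c_i=\operatorname{rk}C_i$. The theorem follows from three assertions, proved in §1.4 and §1.5.

**Lemma 1.4** *$E$ has a handle decomposition with $c_i$ handles of index $i$ for $4\le i\le e-4$ and with the following property. Let $H_-$ be the union of the handles of index $\le3$, and $H_+$ the union of those of index $\ge e-3$. Then $C_*(\widetilde H_-)$ and $C_*(\widetilde H_+)$ are simply equivalent to complexes in degrees $[0,3]$ of ranks $c_0+\dots+c_3$ and $c_{e-3}+\dots+c_e$, respectively.*

Let $D^2=\{\xi\in\mathbf R^2:|\xi|\le2\}$.

**Lemma 1.5** *Let $H$ be $H_-$ or $H_+$. There are a compact $(n-2)$-manifold $Z$ built of handles of index $\le3$, an embedding $Z\times D^2\subset M$, and a section $s:Z\times D^2\to\operatorname{int}H$ of $p$ that is a simple homotopy equivalence to $H$.*

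For such a $Z$, let $Z_0$ be the complement of an open collar. Choose a smooth function $a$ on $Z$ that vanishes on $Z_0$, has positive derivative along the collar, and equals 1 on $\partial Z$. Put
$$u(x,\xi)=a(x)+\tfrac12|\xi|^2,\qquad (x,\xi)\in Z\times D^2 .$$

**Theorem 1.6** *Let $Z$ be a compact connected manifold of dimension $n-2\ge6$ built of handles of index $\le3$. Let $C'$ be a complex in degrees $[0,3]$ simply equivalent to $C_*(\widetilde Z)$. Then a Hamiltonian isotopy of $T^*(Z\times D^2)$, with compact support lying over $\{u<\frac14\}$, takes the graph of $du$ to a manifold meeting the zero section transversally in exactly $\operatorname{rk}C'$ points. The corresponding Legendrian isotopy of $j^1u$ changes $z$ by less than $\frac14$.*

*Proof of Theorem 1.1.* Apply Lemma 1.5 to $H_\pm$, obtaining $Z_\pm$, $s_\pm$ and $u_\pm$. Take a tubular neighbourhood of the image of $s_\pm$ in $\operatorname{int}H_\pm$ formed by discs $|w|\le2$ in the fibres of $p$. Put $N_\pm=\{u_\pm+\frac12|w|^2\le\frac12\}$.

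The inclusion $N_\pm\subset H_\pm$ is a simple homotopy equivalence. Both manifolds are built of handles of index $\le3\le e-3$, so removing their spines does not change fundamental groups. Thus $H_\pm\setminus\operatorname{int}N_\pm$ is an $s$-cobordism, and therefore a product.

It follows that there is a function $h$ on $E$ such that
$$h=u_-+\tfrac12|w|^2\ \text{ near }N_-,\qquad h=2-u_+-\tfrac12|w|^2\ \text{ near }N_+,$$
while outside $N_\pm$ it takes values in $(\frac12,\frac32)$ and has exactly $c_4+\dots+c_{e-4}$ critical points, all of them Morse.

After a small generic perturbation away from $N_\pm$, the function $h$ generates an embedded $\Lambda_h$. Indeed, if the fibre has dimension $k$, a double point imposes $n+2k+1$ conditions on the $(n+2k)$-dimensional space of pairs of points in one fibre.

The part of $\Lambda_h$ in $\{z\le\frac12\}$ is the 1-jet of $u_-$ over $\{u_-\le\frac12\}$. Deform it by Theorem 1.6, with the complex given by Lemma 1.4. The moving points stay in $\{z<\frac12\}$, so they meet no other part of $\Lambda_h$. Treat $\{z\ge\frac32\}$ in the same way, after the reflection $z\mapsto2-z$. The result is an $E$-quasifunction with $\sum c_i=\mu(E)$ critical points, all non-degenerate.

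If $E=M$, the two Hamiltonian isotopies are supported over the disjoint sets $N_\pm$. They act on the graph of $dh$, which is itself a Hamiltonian image of the zero section. This proves the second assertion. □

## 1.4 Proofs of Lemmas 1.4 and 1.5

*Proof of Lemma 1.4.* Let $D$ be the complex of any handle decomposition of $E$. Take an isomorphism $D\oplus T\to C\oplus T'$ from Lemma 1.2(ii), and create $T$ by (H1). Realize the changes of basis in degrees $3,\dots,e-3$ by (H2). Cancel by (H3) the summands of $T'$ that lie in these degrees.

The middle handles now have the required numbers. The complex of $H_-$ differs by simple changes of basis from the sum of $C_{\le3}$ and some elementary complexes. Turning the handles upside down gives the assertion for $H_+$. □

*Proof of Lemma 1.5.* We first build $Z$ with a simple equivalence $\gamma:Z\to\operatorname{int}H$ and a stable isomorphism $TZ\cong\gamma^*p^*TM$. This is the construction of thickenings in [22], with one handle of $Z$ for each handle of $H$.

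Let $Z'$ be the part already built, and let the next handle have index $i\le3$. The pair $(Z',\partial Z')$ is 2-connected and $\dim\partial Z'\ge5$. So the attaching map is represented by an embedded sphere $S^{i-1}\subset\partial Z'$. The core of the handle of $H$ gives a stable framing of the normal bundle of this sphere. That bundle has rank at least 3, so the stable framing comes from a true framing. Attach the handle along it.

Since $Z$ has a spine of dimension at most 3, we get $TZ\oplus\mathbf R^2\cong\gamma^*p^*TM$. By Hirsch's theorem [12], $p\gamma$ can be $C^0$-approximated by an immersion with trivial normal bundle. Lift this immersion to a map into $\operatorname{int}H$ close to $\gamma$.

Since $n>6$, we may take the immersion to be injective on the spine, and hence on a neighbourhood of the spine. Shrink $Z$ into this neighbourhood by an isotopy. Finally, extend the lift over a thin tubular neighbourhood $Z\times D^2$. □

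## 1.5 Proof of Theorem 1.6

The idea is to rotate the Lagrangian manifold in the $\xi$-directions so that the minimum along $Z_0$ becomes a saddle. This creates no new intersections with the zero section, and it raises the local Morse indices by 2, into the range of Lemma 1.3. The last step, inserting a stabilized Morse function near a critical submanifold, has a counterpart for fixed points in [16].

*Step 1: a model function.* Let $b\ge0$ be a proper Morse function on $\operatorname{int}Z$, with indices $\le3$, which has positive derivative along the collar. Put $G_0=b(x)-\frac12|\xi|^2$ on $\operatorname{int}Z\times\mathbf R^2$.

For large $c$, the set $V=\{|G_0|\le c\}$ is a cobordism, trivial outside a compact set, with
$$\partial_-V\cong\operatorname{int}Z\times S^1,\qquad\partial_+V\cong\partial Z\times\mathbf R^2 .$$
The kernel of $\pi_1\partial_-V\to\pi_1V$ is $\mathbf Z$. Also $\pi_1\partial Z=\pi_1Z$, because $\dim Z\ge6$. The complex of $G_0$ is that of $b$ shifted by 2, so it lies in degrees $[2,5]$.

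Lemma 1.3 gives a Morse function $G$ with exactly $\operatorname{rk}C'$ critical points, equal to $G_0$ outside a compact set. Pushing along the collar, we may assume that this set lies in $\operatorname{int}Z_0\times\mathbf R^2$.

*Step 2: rotation.* Let $y,\eta$ be the momenta conjugate to $x,\xi$, and put $\zeta=\xi+i\eta\in\mathbf C^2$. Choose two functions:

- a non-increasing function $\beta$, equal to 1 near 0 and to 0 on $[\frac18,\infty)$;
- a function $\kappa$ with $0\le\kappa'\le\frac\pi4$, with $\kappa'=\frac\pi4$ near 0, and with $\kappa=0$ on $[\varepsilon^2,\infty)$.

Note that $-\varepsilon^2\le\kappa\le0$ on $[0,\infty)$. Consider the Hamiltonian $\mathcal H=\beta(a(x))\,\kappa(|\zeta|^2)$, cut off for large $|y|$. We choose signs so that its flow is
$$\dot x=0,\qquad\dot y=\kappa\beta'\,da,\qquad\dot\zeta=2i\beta\kappa'\,\zeta .$$
The graph of $du$ consists of the points $y=da$, $\zeta=(1+i)\xi$. At time 1 such a point goes to
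$$y=(1+\kappa\beta')\,da,\qquad\zeta=\sqrt2\,e^{i(\theta+\pi/4)}\xi,\qquad\theta=2\beta\kappa'\in[0,\tfrac\pi2].$$
Here $\kappa\beta'\ge0$ and $\sin(\theta+\frac\pi4)>0$. So the image $L$ meets the zero section exactly along $Z_0\times0$. Near this set $\theta=\frac\pi2$, and $L$ is the graph of $dv$, where
$$v=a(x)-\tfrac12|\xi|^2 .$$
The Legendrian lift satisfies $\dot z=\eta\cdot\dot\xi+\mathcal H=O(\varepsilon^2)$. Fix $\varepsilon$ small.

*Step 3: insertion of the model.* Let $\chi$ be a cut-off function equal to 1 near $Z_0\times0$ and supported in the region where the above description of $L$ holds. Put $g=G+\frac12|\xi|^2$ and
$$v_\delta=v+\delta^2\chi(x,\xi)\,g(x,\xi/\delta).$$
Outside a compact set $g=b(x)$, so $v_\delta-v=O(\delta)$ in the $C^1$ norm. For small $\delta$, therefore, the graph of $dv$ can be moved to that of $dv_\delta$ without touching the rest of $L$. The Hamiltonian is $v_\delta-v$, cut off near this graph, and $z$ changes by $O(\delta^2)$.

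On the closure of $\{0<\chi<1\}$ we have $dv\ne0$, so no critical points appear there. Where $\chi=1$,
$$v_\delta=a(x)+\delta^2G(x,\xi/\delta).$$
Over the collar this function has positive derivative in the collar direction. Over $Z_0$ its critical points are those of $G$, rescaled, and for small $\delta$ they all lie in the interior of $\{\chi=1\}$. Thus there are exactly $\operatorname{rk}C'$ intersection points, all transversal. □

# 2 Lagrangian intersections

Write $\operatorname{Mor}(M)$ for the least number of critical points of a Morse function on $M$.

**Theorem 2.1** *For every $n\ge8$ and every $r$ there is a closed manifold $M^n$ such that some Hamiltonian image of the zero section of $T^*M$ meets the zero section transversally in fewer than $\operatorname{Mor}(M)-r$ points.*

*Proof:* By Theorem 1.1 it suffices to make $\operatorname{Mor}(M)-\mu(M)$ large. We use Damian's groups [7] and count as in [16].

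Let $\Gamma=A_5^k$. The least number $d$ of generators of $\Gamma$ tends to infinity with $k$, but the augmentation ideal $I\subset\mathbf Z\Gamma$ is generated by two elements [6]. Let $X$ be a closed oriented 4-manifold with $\pi_1X=\Gamma$ and Euler characteristic $\chi=2+b_2(X)$. It has a handle complex $D$ with ranks $1,r_1,r_2,r_3,1$, where $r_2=\chi-2+r_1+r_3$ and $\partial D_1=I$.

Add two elementary summands in degrees $2,1$. By elementary changes of basis, make the two new basis vectors of $D_1$ map to generators of $I$, and make all the others cycles.

Each of these cycles is the boundary of a unimodular vector of $D_2$. While such a cycle remains, $r_2\ge r_1\ge3$. For finite $\Gamma$, elementary matrices act transitively on unimodular vectors of length $\ge3$ over $\mathbf Z\Gamma$ [2]. So these cycles split off one at a time in elementary summands. Doing the same for the dual complex, we reach ranks $1,2,\chi+2,2,1$.

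Hence $M=X\times S^{n-4}$ has $\mu(M)\le2\chi+16$. On the other hand, let a Morse function on $M$ have $c_i$ critical points of index $i$. Then $c_1\ge d$, and the Morse inequalities give $c_2-c_1+c_0\ge\chi-1$. So $c_0+c_1+c_2\ge\chi-1+2d$, and the same holds for the three top indices. Therefore $\operatorname{Mor}(M)-\mu(M)\ge4d-18$. □

# 3 The least number of diameters

## 3.1 Introduction

Let $f:M^n\to\mathbf R^N$ be an embedding of a closed connected manifold. A *diameter* is a chord perpendicular to $f(M)$ at both ends. Equivalently, it is a critical point of $|f(x)-f(y)|^2$ on the space of unordered pairs of distinct points. We call $f$ *generic* if these critical points are Morse. For immersions one also requires transversal self-intersections, so for $N>2n$ a generic immersion is an embedding.

Let $W$ be the complement of an open invariant tubular neighbourhood of the diagonal in $M\times M$, divided by the transposition. Let $\nu(M)$ be the least number of critical points of a Morse function on $W$ that has $\partial W$ as its minimum level and is regular there.

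**Theorem 3.1** *Every generic embedding of $M$ in a Euclidean space has at least $\nu(M)$ diameters. For all sufficiently large $N$, some generic embedding of $M$ in $\mathbf R^N$ has exactly $\nu(M)$ diameters.*

Morse theory on $W$ was used for lower bounds by Takens and White [20] and by Duzhin [9]. The new part of Theorem 3.1 is the converse. Pushkar's bound [17, Theorem 3.1], valid for all generic immersions, is shown there to be attained for spheres, and a construction is indicated for products of two spheres. We obtain the following.

**Theorem 3.2** *If $M$ has a Morse function with $m$ critical points, then*
$$\tfrac12\bigl(B^2+(n-1)B\bigr)\le\nu(M)\le\tfrac12\bigl(m^2+(n-1)m\bigr).$$

**Corollary 3.3** *If $M$ has a Morse function with $B$ critical points, then the least number of diameters, over all generic immersions in all Euclidean spaces, is $\frac12(B^2+(n-1)B)$. This applies to all surfaces, tori and projective spaces.*

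## 3.2 Proof of Theorem 3.1

For an embedding $f$ and small $\varepsilon$, the set of unordered pairs with $|f(x)-f(y)|^2\ge\varepsilon$ is diffeomorphic to $W$. This gives the lower bound.

For the converse, embed $M$ in the unit sphere $S\subset\mathbf R^k$ and put $\rho=|x-y|^2$. Choose $\varepsilon$ so small that $U=\{\rho\le\varepsilon\}\subset M\times M$ is a tubular neighbourhood of the diagonal on which $|\nabla\rho|\ge c\sqrt\rho$, with $c>0$.

After adjustment in a collar, an optimal Morse function on $W$ lifts to $\rho\gamma$, where $\gamma$ is a positive symmetric function on $M\times M$ equal to 1 on $U$. Approximate $\gamma$ in $C^2$ by a symmetric polynomial $\gamma_1$, and put $\psi=\rho\gamma_1$. If the approximation is close enough, then:

- $\psi\ge c_1\rho$ on $M\times M$, with $c_1>0$;
- $d\psi(\nabla\rho)>0$ on $U$ off the diagonal;
- outside $U$, $\psi$ has exactly $\nu(M)$ pairs of critical points, all Morse.

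We now use positive definite kernels, in the manner of Schoenberg [18]. Put
$$K_L(x,y)=\Bigl(\frac{1+\langle x,y\rangle}2\Bigr)^L=\Bigl(1-\frac\rho4\Bigr)^L,\qquad x,y\in S .$$
We claim that the kernel $K_L-L^{-k}\psi$ is positive semidefinite on $L^2(S)$ for large $L$.

Let $\mathcal P$ be the space of polynomials on $S$ of degree at most $\deg\psi$. The operator $\psi$ preserves $\mathcal P$ and vanishes on $\mathcal P^\perp$. The operator $K_L$ is positive semidefinite. It is rotation invariant, so it acts by a scalar on the spherical harmonics of each degree, and it preserves $\mathcal P$ and $\mathcal P^\perp$.

Integrating over the cap $\rho\le1/L$ gives $I_L:=\int_SK_L(x,y)\,dy\ge c_2L^{-(k-1)/2}$. The kernels $K_L/I_L$ form an approximate identity. So for large $L$ we have $K_L\ge I_L/2$ on the finite-dimensional space $\mathcal P$. Since $L^{-k}/I_L\to0$, the claim follows.

The kernel is a polynomial, so it has finite rank. It therefore equals $\langle f(x),f(y)\rangle$ for a polynomial map $f:S\to\mathbf R^N$. It equals 1 on the diagonal, and hence
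$$\tfrac12|f(x)-f(y)|^2=1-K_L+L^{-k}\psi .$$
On $M\times M$ the right side is at least $L^{-k}c_1\rho$, so $f|_M$ is an embedding.

On $U$ off the diagonal, both $1-K_L$ and $\psi$ increase along $\nabla\rho$, so there are no critical points. Outside $U$ the critical points are those of $\psi-L^kK_L$. There $L^kK_L\to0$ in $C^2$. So for large $L$ the embedding is generic and has exactly $\nu(M)$ diameters. The same holds in any larger Euclidean space. □

## 3.3 Proof of Theorem 3.2

The left inequality follows from Theorem 3.1 and Pushkar's bound.

Let $h$ be the given Morse function. Replacing $h$ by $-h$ if necessary, assume that the sum of its indices is at most $nm/2$. Choose a metric that is Euclidean near each critical point, in coordinates where $h=\text{const}+\sum\lambda_ix_i^2$ with distinct $\lambda_i$.

Parametrize a neighbourhood of the diagonal by $(x,y)=(\exp_qv,\exp_q(-v))$. Let $\kappa(t)$ equal $\log t+\text{const}$ near 0, satisfy $\kappa''<0$ on $(0,\varepsilon^2)$, and vanish for $t\ge\varepsilon^2$. Put
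$$\phi=h(x)+h(y)+\kappa(|v|^2).$$
On the space of unordered pairs, the set $\{\phi\ge-c\}$ is diffeomorphic to $W$ for large $c$.

Outside the tube $|v|<\varepsilon$, the critical points of $\phi$ are the $\binom m2$ pairs of distinct critical points of $h$. Inside the tube, suppose first that $q$ lies outside fixed small balls about the critical points. The horizontal lift of $\nabla h$ preserves $|v|$, and the derivative of $\phi$ along it is $2|\nabla h|^2+O(\varepsilon)>0$.

If $q$ lies in one of the balls, then
$$\phi=\text{const}+2\sum\lambda_iq_i^2+2\sum\lambda_iv_i^2+\kappa(|v|^2).$$
At a critical point $q=0$, the vector $v$ lies on the $i$-th axis for some $i$, and $\kappa'=-2\lambda_i$. This gives one pair $\pm v$ for each negative $\lambda_i$. The Hessian in $v$ has the nonzero eigenvalues $4(\lambda_j-\lambda_i)$, $j\ne i$, and $4\kappa''v_i^2$.

So $\phi$ is a Morse function with at most $\binom m2+nm/2$ critical points. □

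# 4 Diameters of simply connected manifolds

For a prime $\ell$, let $P_\ell(t)$ be the Poincaré polynomial of $M$ over $\mathbf F_\ell$, and write $P_2(t)=\sum b_it^i$. Put
$$A_2=\tfrac12\bigl(P_2(t)^2-P_2(t^2)\bigr)+\sum_{i\ge1} b_i\,(t^{i+1}+\dots+t^{2i}),$$
and for odd $\ell$ put
$$A_\ell^-=\tfrac12\bigl(P_\ell(t)^2-P_\ell(-t^2)\bigr),\qquad A_\ell^+=\tfrac12\bigl(P_\ell(t)^2+P_\ell(-t^2)\bigr)-P_\ell(t).$$
For a polynomial $A=\sum a_it^i$ write $\chi_i(A)=a_i-a_{i-1}+\dots\pm a_0$. Let $m_i$ be the maximum of $\chi_i(A)$ over all the polynomials $A_2,A_\ell^\pm$, and let $m_{-1}=0$.

**Theorem 4.1** *For every closed connected manifold $M^n$,*
$$\nu(M)\ge\sum_{i=0}^{2n}(m_i+m_{i-1}).$$
*If $M$ is simply connected, equality holds.*

Using $A_2$ alone gives $A_2(1)=\frac12(B^2+(n-1)B)$, which is Pushkar's bound.

**Example.** Let $M$ be a simply connected 5-manifold with $H_2(M,\mathbf Z)=\mathbf Z_3^2$. Then $(m_0,\dots,m_{10})=(0,0,2,0,3,4,0,3,0,1,0)$. So the least number of diameters of a generic embedding is 26, whereas Pushkar's bound is 6. For connected sums of copies of $M$ that bound stays equal to 6, while $\nu\ge A_3^-(1)$ tends to infinity.

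*Proof of Theorem 4.1.* Let $\widetilde W$ be the double covering of $W$ by ordered pairs, and let $R=\mathbf Z[\mathbf Z_2]$. The residue fields of $R$ are $\mathbf F_2$ and the fields $\mathbf F_\ell^\pm$, $\ell$ odd, on which the generator acts by $\pm1$.

The Poincaré polynomials of $(W,\partial W)$ with these coefficients are $A_2$ and $A_\ell^\pm$. For $\mathbf F_2$ this is the Poincaré dual of the known homology of the space of unordered pairs [3], [21]. For odd $\ell$, take the eigenspaces of the transposition on the homology of $M\times M$ modulo the diagonal, and use the Künneth formula.

Let a Morse function on $(W,\partial W)$ have $c_i$ critical points of index $i$, and put $c=\sum c_it^i$. If $A$ is the polynomial of the residue field $F$, the Morse complex over $R$ satisfies
$$\chi_i(c)-\chi_i(A)=\operatorname{rank}(\partial_{i+1}\otimes F).$$
Since $c_i=\chi_i(c)+\chi_{i-1}(c)$, the inequality follows.

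Call a complex over $R$ *reduced* if each of its differentials vanishes over some residue field. Equality holds as soon as some Morse function has a reduced complex. We construct such a function for simply connected $M$. If $n\le3$, then $M$ is a sphere (by Perelman's theorem when $n=3$), and Theorem 3.2 already gives equality. So let $n\ge4$.

The boundary $\partial W$ is the projectivization of $TM$. Take a plane $\mathbf RP^2$ in one of its fibres and push it into the interior of $W$. Let $Y$ be its tubular neighbourhood, and put $V=W\setminus\operatorname{int}Y$. Both boundary components of $V$ have the same fundamental group $\mathbf Z_2$ as $V$. So $V$ has a handle decomposition with indices in $[2,2n-2]$ [13].

By Lemma 4.2 below, the complex of this decomposition is equivalent to a reduced one in the same degrees. The equivalence is simple, since $\mathrm{Wh}(\mathbf Z_2)=0$. By Lemma 1.3, we may assume that the complex itself is reduced.

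Turning a decomposition upside down transposes the differentials and applies an automorphism of $R$, so it preserves reducedness. We therefore build $W$ starting from $Y$. The resulting complex $\widehat C$ consists of the cells $y_0,y_1,y_2$ of $\mathbf RP^2$ and of a reduced complex $C'$ of the pair $(W,Y)$, which begins in degree 2. We check that $\widehat C$ is reduced.

The differentials $\widehat\partial_1,\widehat\partial_2$ vanish over $\mathbf F_2$, because $H_0(W,\mathbf F_2)$ and $H_1(W,\mathbf F_2)$ are nonzero. For $i\ge4$ we have $\widehat\partial_i=\partial_i'$. It remains to consider $\widehat\partial_3$.

Let $\partial_3'$ vanish over $F$. This means that $\dim H_2(W,Y;F)=\operatorname{rk}C_2'$. Since $n\ge4$, for odd $\ell$ we have
$$H_2(\widetilde W,\widetilde Y;\mathbf F_\ell)=H_2(M,\mathbf F_\ell)\oplus H_2(M,\mathbf F_\ell),$$
and the transposition exchanges the summands. Its two eigenspaces have equal dimension. So we may assume that $F$ is $\mathbf F_2$ or $\mathbf F_\ell^+$.

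The image of $\widehat\partial_3\otimes F$ lies in $Fy_2$. Over $\mathbf F_\ell^+$ the cell $y_2$ is not a cycle. Over $\mathbf F_2$ it is not a boundary, because the square of the class of the double covering is nonzero on it. In both cases $\widehat\partial_3\otimes F=0$. □

**Lemma 4.2** *Every finite free complex over $R$ is isomorphic to the sum of a reduced free complex and elementary complexes.*

*Proof:* Suppose the matrix $Q$ of some differential vanishes over no residue field. We find vectors $x,y$ over $R$ with $x^TQy=1$.

Identify $R$ with the ring of pairs of integers congruent modulo 2. Then $Q=(Q_+,Q_-)$, where each integer matrix $Q_\pm$ has coprime entries, and both have the same reduction $\bar Q\ne0$ modulo 2. Choose vectors modulo 2 with $\bar x^T\bar Q\bar y=1$. It suffices to lift them, for each sign separately, to integer vectors with $x^TQ_\pm y=1$.

Put $Q_\pm$ in Smith normal form $\operatorname{diag}(1,d_2,\dots)$, and lift $\bar y$ to a vector $y$ with first coordinate 1 or 2. Then $Q_\pm y$ has first coordinate 1 or 2 and is nonzero modulo 2, so it is primitive. Take $x_1$ with $x_1^TQ_\pm y=1$. Any lift $x_0$ of $\bar x$ has $x_0^TQ_\pm y=1+2j$ for some integer $j$, and $x=x_0-2jx_1$ is the required lift.

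The vectors $y$ and $Qy$ span an elementary direct summand. The complementary modules are stably free. They are therefore free, since $R$ is a commutative Noetherian ring of dimension one [2]. Conclude by induction on the rank. □

# 5 Limits of the results

Theorem 1.1 needs some restriction on the dimension of the base. If $M$ is a point, the least number of critical points of an $E$-quasifunction is $\operatorname{Mor}(E)$, which can exceed $\mu(E)$ by §2. I have not determined whether the second assertion of Theorem 1.1 holds for $3\le n\le7$. Degenerate critical points are not treated here.

In Theorem 3.1 the dimension $N$ depends on $M$, and the proof gives no bound for it in terms of $n$. The lower bound $\nu(M)$ holds for embeddings of every codimension. For immersions with double points, which occur only when $N\le2n$, I do not know whether it holds, except when it coincides with Pushkar's bound.
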